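# Extremal Kähler, Einstein–Maxwell and Sasaki metrics for every Kähler class of a toric del Pezzo surface

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Kähler class on the blow-up of $\mathbb P^2$ at three non-collinear points contains an extremal metric. This completes the solution of Calabi's problem for toric del Pezzo surfaces. We also prove that every Kähler class on a toric del Pezzo surface contains a conformally Einstein–Maxwell metric, and that the circle bundle of every polarization carries a Sasaki metric of constant scalar curvature. All three results follow from one stability theorem, proved by hand using the projective twist of the moment polygon.

## 1. Introduction

The toric del Pezzo surfaces are $\mathbb P^2$, $\mathbb P^1\times\mathbb P^1$, and the blow-ups $X_1,X_2,X_3$ of $\mathbb P^2$ at one, two or three general points. Let $P$ be the Delzant polygon of a Kähler class $\Omega$ on one of them, and let $d\sigma$ be lattice length on $\partial P$. For an affine function $f>0$ on $P$, put
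$$F(\varphi)=2\int_{\partial P}\frac{\varphi}{f^3}\,d\sigma-\int_P\frac{\varphi\,\zeta_f}{f^5}\,dx ,$$
where $\zeta_f$ is the unique affine function for which $F$ vanishes on affine functions. Consider the equation
$$\operatorname{Scal}(f^{-2}g)=\zeta_f \tag{1}$$
for a torus-invariant Kähler metric $g$ in $\Omega$. It contains three classical problems [AM, AC].

* If $f=1$, its solutions are Calabi's extremal metrics.
* If $\zeta_f$ is constant, then $f^{-2}g$ is a conformally Kähler, Einstein–Maxwell (cKEM) metric. Constancy of $\zeta_f$ is the vanishing of the cKEM Futaki invariant.
* If $\Omega=2\pi c_1(\mathcal L)$, then $f$ defines a Reeb field on the unit circle bundle of $\mathcal L^{-1}$. A solution gives a Sasaki metric with transverse scalar curvature $\zeta_f/f$. Constancy of $\zeta_f/f$ is the vanishing of the transversal Futaki invariant.

### Previous results

*Extremal metrics.* Every class on $\mathbb P^2$, $\mathbb P^1\times\mathbb P^1$ and $X_1$ contains one [Ca]. On $X_2$, after the partial results of [CLW, L1], Luo and Chen verified stability for all classes in 2020 (see [DM, §1]).

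On $X_3$, LeBrun [L1] proved existence when $(c_1\cdot\Omega)^2/\Omega^2\le 8.75$. This ratio is unbounded on the Kähler cone. Wang and Zhou [WZ] treated the classes with vanishing Futaki invariant, and gluing [APS] covers certain classes near the boundary of the cone. I know of no result covering the whole cone. For general toric surfaces existence can fail [D1, WZ].

*cKEM metrics.* These are classified on $\mathbb P^2$, $\mathbb P^1\times\mathbb P^1$ and $X_1$ [L2, AM, FO, V]. On $X_2$ and $X_3$, the examples I know are the Einstein metric of [CLW], Kähler metrics of constant scalar curvature, and small deformations [La].

*Sasaki metrics of constant scalar curvature.* Legendre [Le2] proved existence when $P$ is a quadrilateral. Over $X_2$ and $X_3$, existence was known for the anticanonical polarization [FOW] and when the base has constant scalar curvature.

### New results

**Theorem A.** *Let $X$ be a toric del Pezzo surface and $\Omega$ any Kähler class on $X$.*

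1. *$\Omega$ contains an extremal Kähler metric.*
2. *$\Omega$ contains a Kähler metric conformal to an Einstein–Maxwell metric. A positive affine function $f$ occurs as the conformal factor if and only if its cKEM Futaki invariant vanishes.*
3. *If $\Omega=2\pi c_1(\mathcal L)$, the circle bundle of $\mathcal L^{-1}$ carries a toric Sasaki metric of constant scalar curvature. A toric Reeb field occurs if and only if its transversal Futaki invariant vanishes.*

Part 1 is new for $X_3$. Parts 2 and 3 are new for $X_2$ and $X_3$.

Call $(P,f)$ *uniformly stable* if there are an interior point $x_0$ and $\varepsilon>0$ such that $F(\varphi)\ge\varepsilon\int_{\partial P}\varphi\,d\sigma$ for all continuous convex $\varphi\ge\varphi(x_0)=0$.

**Theorem B.** *Let $P$ be the polygon of any Kähler class on a toric del Pezzo surface. Suppose that $f=1$, or that $\zeta_f=\gamma_0+\gamma_1f$ with constants $\gamma_0,\gamma_1\ge0$. Then $(P,f)$ is uniformly stable.*

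The proof of Theorem B is self-contained. To pass to metrics we use the following known result.

**Existence Theorem.** *If $P$ is a Delzant polygon and $(P,f)$ is uniformly stable, then (1) has a torus-invariant solution in $\Omega$.*

Indeed, uniform stability implies that the weighted Mabuchi energy is coercive modulo the complex torus ([D1, ZZ]; for general weights see [J, §7] and [DJL, §5]). Coercivity implies existence by Chen–Cheng and He [CC, He] when $f=1$. For arbitrary positive weights, here $f^{-3}$ and $f^{-5}$, this implication is proved in the preprint of Jubert and Pan [JP]. Theorem A(1) does not depend on [JP].

### Method

Viza de Souza [V] proved weighted stability on Hirzebruch surfaces by using the twist of Apostolov–Calderbank [AC] to remove the weight. The twisted polygon is then a quadrilateral of a type that is automatically stable [Le1, V].

We use the same twist on pentagons and hexagons, for which no explicit solutions are available. Following an idea of Donaldson [D1], we cut the twisted polygon along a worst crease. One of the two pieces is then a triangle, a quadrilateral, or comparable to a quadrilateral. Enough of the del Pezzo structure survives the twist to exclude each possibility.

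## 2. The twist, and reduction to creases

The projective map $x\mapsto x/f(x)$, with origin in $P$, gives the half-plane $\{f>0\}$ a second affine structure, which we call *twisted*. Segments and convex sets are the same in both structures. A function $\varphi$ is affine, or convex, exactly when $\varphi/f$ is so in the twisted structure. The Jacobian of the map is $f(0)f^{-3}$, so $d\mu=f^{-3}dx$ is a twisted Lebesgue measure.

If $l\ge0$ is the affine function with primitive differential defining an edge, put $L=l/f$. On the line of that edge, $ds=f^{-2}d\sigma$ satisfies $|dL\wedge ds|=d\mu$. Hence, for a segment $I$ in this line and $w\in P$,
$$\mu(\operatorname{conv}(I,w))=\tfrac12\,s(I)\,L(w). \tag{2}$$

Let $A=\zeta_f/f$, a twisted affine function. For a subpolygon $R\subset P$ set
$$\mathcal F_R(\varphi)=2\int_{R\cap\partial P}\varphi\,ds-\int_RA\varphi\,d\mu,\qquad \mathcal F=\mathcal F_P .$$
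Then $F(\varphi)=\mathcal F(\varphi/f)$, which is the key identity of [V].

In the rest of this section, and from Lemma 3 through Section 5, "affine" refers to the twisted structure. Write $\ell_+=\max(\ell,0)$, and call an affine $\ell$ a *crease function* if it takes both signs on $P$.

Fix a Euclidean metric for the twisted structure. If $|\nabla\ell|=1$ and $t=\max_P\ell>0$, integration along lines parallel to $\nabla\ell$ gives $\int_P\ell_+d\mu\le Ct\int_{\partial P}\ell_+ds$. So there is $t_0>0$ such that
$$\mathcal F(\ell_+)\ge\int_{\partial P}\ell_+\,ds>0\qquad\text{if }|\nabla\ell|=1,\quad 0<\max_P\ell\le t_0. \tag{3}$$

The next lemma is a version of results in [D1, WZ].

**Lemma 1.** *If $A>0$ on $P$ and $\mathcal F(\ell_+)>0$ for every crease function $\ell$, then $(P,f)$ is uniformly stable.*

*Proof.* Let $x_0$ be the barycentre of $ds$. By (3) and compactness, there is $\varepsilon>0$ with $\mathcal F(\ell_+)\ge\varepsilon\int\ell_+ds$ whenever $\ell(x_0)\le0$.

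Let $\varphi\ge\varphi(x_0)=0$ be continuous and convex, with boundary mean $1$. We need a positive lower bound for $\mathcal F(\varphi)$ independent of $\varphi$.

Take a finite set $Z\subset\partial P$ containing the vertices. Let $\psi\ge\varphi$ be the largest convex function equal to $\varphi$ on $Z$. Its domains of linearity are polygons with vertices in $Z$, so they are separated by non-crossing chords of $P$. Thus $\psi=h+\sum_j(\ell_j)_+$, with $h$ affine and $\ell_j(x_0)\le0$. Since $h(x_0)=\psi(x_0)$,
$$\mathcal F(\varphi)+2\int_{\partial P}(\psi-\varphi)\,ds\ \ge\ \varepsilon\, s(\partial P)\,(1-\psi(x_0))_+ +\int_PA(\psi-\varphi)\,d\mu .$$
The integral on the left tends to $0$ as $Z$ becomes dense.

If $\psi(x_0)\le\frac12$, the first term on the right gives the required bound. Otherwise $\psi$ has mean at least $\frac12$ on every disc in $P$ centred at $x_0$. By convexity along rays, $\varphi$ has mean at most $Cr$ on such a disc of radius $r$. Fixing a small $r$ with $Cr\le\frac14$, the second term gives the bound. ∎

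## 3. Del Pezzo polygons

From now through Section 5, assume the hypotheses of Theorem B. In a suitable lattice basis, the inward normals of $P$ are among
$$n_0,\dots,n_5=(1,0),\ (0,1),\ (-1,1),\ (-1,0),\ (0,-1),\ (1,-1),$$
with indices taken modulo 6. Put
$$l_i=\langle n_i,\cdot\rangle-\min_P\langle n_i,\cdot\rangle,\qquad L_i=l_i/f,\qquad E_i=P\cap\{l_i=0\}.$$
Each $E_i$ is an edge or a vertex, of lattice length $e_i\ge0$. We have $l_{i-1}+l_{i+1}=l_i+e_i$, and therefore
$$L_i\le L_{i-1}+L_{i+1}\quad\text{on }P. \tag{4}$$

Define a nonconstant function $\theta$ as follows. If $f$ is nonconstant, let $\theta=\max_Pf-f$. If $f$ is constant, scale it to $1$ and let $\theta=\zeta_1-\min_P\zeta_1$, unless $\zeta_1$ is constant, in which case let $\theta=l_0$.

After a lattice rotation and a translation, $z=E_0\cap E_1$ is the origin and
$$\theta=d_1x_1+d_2x_2,\qquad d_1,d_2\ge0 .$$
The coordinates $x_1,x_2$ always refer to the original structure. In all cases,
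$$f\text{ is a nonincreasing function of }\theta,\qquad dA=kf^{-2}d\theta\ \text{ for a constant }k\ge0. \tag{5}$$

Two boundary arcs join $z$ to $z'=E_3\cap E_{-2}$:

* $E_1,E_2,E_3$, with directions $(1,0),(1,1),(0,1)$;
* $E_0,E_{-1},E_{-2}$, with directions $(0,1),(1,1),(1,0)$.

Both $\theta$ and $A$ are nondecreasing along each arc. We have
$$l_1=x_2,\qquad l_2=x_2-x_1+e_1,\qquad l_3=e_1+e_2-x_1 .$$
The reflection $x_1\leftrightarrow x_2$, $i\leftrightarrow1-i$ gives the other three functions and preserves the whole setup.

**Lemma 2.** *$A>0$ on $P$.*

For $f=1$ this was found by LeBrun [L1] using computer algebra. Here is a direct proof.

*Proof.* If $\zeta_f=\gamma_0+\gamma_1f$ with $\gamma_0,\gamma_1\ge0$, the claim is clear, because $F(1)=0$ forces $\zeta_f\ne0$. So let $f=1$.

For an affine function $h$, let $\delta(h)$ be its mean over $\partial P$ minus its mean over $P$. We first show that
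$$|\delta(l_i)|<\tfrac1{16}\max_Pl_i\quad\text{for every }i. \tag{6}$$
By symmetry and scaling, take $l_i=x_2$ with maximum $1$, and $D=e_0-e_3\in[0,1]$. Put $e=e_1$. The top edge has length $e+D$, and the width of $P$ at height $t$ is $e+e_0-(e_0-t)_+-(t-1+e_3)_+$. Integrating,
$$\delta=D\left[\frac1{2(2+2e+D)}-\frac{g/2+D^2/12}{e+D/2+g}\right],\qquad g=\frac{e_0(1-e_0)+e_3(1-e_3)}2 .$$
We may assume $D>0$. The second fraction increases with $g$, and $D(1-D)/2\le g\le(1-D^2)/4$ because $e_0,e_3\in[0,1]$.

For the upper bound, take the least value of $g$ and put $t=2e+2D-D^2$. Using Cauchy–Schwarz in the second step,
$$\delta\le\frac{D}{2(t+7/4)}-\frac{D^2}{6t}\le\frac47\cdot\frac D2\Bigl(1-\sqrt{D/3}\Bigr)^2\le\frac3{56}<\frac1{16}.$$

For the lower bound, take the greatest value of $g$ and put $t=4e+1+3D/2$. The second fraction is then
$$\frac{3-D^2}{6(4e+1+2D-D^2)}\le\frac1{2t},$$
and the first is at least $1/(t+4)$. So $-\delta\le D(4-t)/(2t(t+4))$, which is nonpositive if $t\ge4$. If $t<4$, use $D\le2(t-1)/3$ to get
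$$-\delta\le\frac{(t-1)(4-t)}{3t(t+4)}<\frac1{16},$$
where the last step is $19t^2-68t+64>0$. This proves (6).

We may assume $\zeta_1$ is nonconstant, so $\zeta_1=\zeta_1(z)+\theta$. Let $H,m,V$ be the maximum, mean and variance of $\theta$ on $P$. Both $x_1$ and $x_2$ are maximal at $z'$, so (6) gives $\delta(\theta)<H/16$. The equations $F(1)=F(\theta)=0$ give
$$\zeta_1(z)+m>0,\qquad \delta(\theta)=\frac{V}{\zeta_1(z)+m}.$$

In polar coordinates about $z$, we have $\int_P\theta^j dx=\frac1{j+2}\int_{\partial P}\theta^jd\nu$ for a measure $\nu\ge0$ independent of $j$. Cauchy–Schwarz then gives $V\ge m^2/8$. The same argument about $z'$ gives $V\ge(H-m)^2/8$. Hence $V\ge mH/16$, and so $\zeta_1(z)+m>16V/H\ge m$. Thus $\min_P\zeta_1=\zeta_1(z)>0$. ∎

**Lemma 3.** *If $\ell$ is a crease function with $\ell(z)=0$, then $\mathcal F(\ell_+)>0$.*

*Proof.* Take $z$ as the origin of the twisted structure. If $\varphi$ is homogeneous of degree one, polar coordinates and (2) give $\mathcal F(\varphi)=\int_{\partial P}\varphi\rho\,ds$, where
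$$\rho(w)=2-\tfrac1{12}L_i(z)\bigl(A(z)+3A(w)\bigr)\qquad(w\in E_i).$$
Along each arc from $z$ to $z'$, both $L_i(z)$ and $A(w)$ are nondecreasing. Also $\rho=2$ on the edges through $z$. Hence, up to finitely many points, $\{\rho<0\}$ is a single arc $J$ in the remaining edges. It has positive length because $\rho\,ds$ annihilates linear functions.

Let $h$ be the linear function equal to $\ell_+$ at the ends of $J$. By convexity, $\ell_+-h\le0$ on $J$ and $\ell_+-h\ge0$ on the rest of $\partial P$. So the integrand in $\mathcal F(\ell_+)=\int(\ell_+-h)\rho\,ds$ is nonnegative.

If $\ell$ changes sign on $J$, the integrand is positive almost everywhere on $J$. Otherwise $h=0$ or $h=\ell$, and the integrand is positive on the interior of an edge through $z$. ∎

## 4. A worst crease

By Lemmas 1 and 2, Theorem B follows once we show that $G(\ell):=\mathcal F(\ell_+)>0$ for all crease functions. **Suppose this fails.**

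Note that $G(-\ell)=G(\ell)$. By (3), the crease functions with $|\nabla\ell|=1$ and $G(\ell)\le0$ form a compact set. By Lemma 3, none of them vanishes at $z$. So $G(\ell)/|\ell(z)|$ attains a minimum $-\lambda\le0$. Fix a minimizer $\ell$ with $\ell(z)=1$, and put
$$P_0=P\cap\{\ell\ge0\},\qquad P_1=P\cap\{\ell\le0\},\qquad [p,q]=P_0\cap P_1 .$$

Name the endpoints so that $P_0\cap\partial P$ runs from $z$ to $p$ through $E_1,\dots,E_b$, and from $z$ to $q$ through $E_0,\dots,E_a$. Here $a\le0$ and $b\ge1$, and $E_b,E_a$ contain the sides of $P_0$ adjacent to the crease at $p,q$ respectively. We write $A_w$ for $A(w)$.

The derivative of $G$ at $\ell$ is $\mathcal F_{P_0}$, and $\mathcal F$ vanishes on affine functions. Minimality therefore gives
$$\mathcal F_{P_0}(h)=-\lambda h(z),\qquad \mathcal F_{P_1}(h)=\lambda h(z)\qquad\text{for all affine }h. \tag{7}$$

Now let $h$ be affine with $h(p),h(q)>0$. For small $t>0$, minimality and (7) give
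$$0\le G(\ell-th)+\lambda(\ell-th)(z)=\mathcal F_{P_0}\bigl((th-\ell)_+\bigr).$$
Use affine coordinates $(\ell,\tau)$ with $\tau(q)=0$ and $\tau(p)=1$. If $d\mu=c\,d\ell\,d\tau$, then $ds=c\,d\ell/L_a(p)$ on $E_a$ and $ds=c\,d\ell/L_b(q)$ on $E_b$. The coefficient of $t^2$ yields
$$\int_0^1(Ah^2)\big|_{[q,p]}\,d\tau\le\frac{2h(q)^2}{L_a(p)}+\frac{2h(p)^2}{L_b(q)}. \tag{8}$$
This one-sided variation is valid even when $p$ or $q$ is a vertex of $P$.

**Lemma 4.** *Neither $P_0$ nor $P_1$ is a triangle.*

*Proof.* Suppose $P_j$ is a triangle. Let $h$ be affine, equal to $-1$ at $p,q$ and to $1$ at the third vertex. Its boundary integrals vanish, and direct integration gives
$$\mathcal F_{P_j}(h)=\tfrac16\mu(P_j)(A_p+A_q)>0 .$$
If $j=0$, the third vertex is $z$, so $h(z)=1$. If $j=1$, then $h(z)<0$. Both contradict (7). ∎

**Lemma 5.** *Let $Q=pp^*q^*q$ be a convex quadrilateral in $\{f>0,\ \ell\ge0\}$ with $L_b(p^*)=L_a(q^*)=0$. Suppose that*
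$$L_a(p^*)\le L_a(p),\quad L_b(q^*)\le L_b(q),\quad A_{p^*}\le A_p,\quad A_{q^*}\le A_q .$$
*Let $\ell^*$ be affine, zero at $p^*,q^*$ and positive at $p,q$. Then for $\varphi=\ell$ and for $\varphi=\ell^*$,*
$$\int_Q\varphi\,\max(A,0)\,d\mu\le2\int_{[p,p^*]\cup[q,q^*]}\varphi\,ds .$$

*Proof.* The function $h=\ell+\ell^*$ is positive on $Q$. Foliate $Q$ by the segments $[q_r,p_r]=Q\cap\{\ell=rh\}$ for $0\le r\le1$, each parametrized affinely by $\tau\in[0,1]$.

Along such a segment, $dr=(d\ell-r\,dh)/h$. So for some $c_r>0$ we have $d\mu=c_rh\,dr\,d\tau$, while $ds$ equals $c_rh(q_r)\,dr/L_a(p_r)$ and $c_rh(p_r)\,dr/L_b(q_r)$ on the two sides. Since $\varphi$ is $rh$ or $(1-r)h$, it suffices to prove
$$\int_0^1\bigl(\max(A,0)\,h^2\bigr)\big|_{[q_r,p_r]}\,d\tau\le\frac{2h(q_r)^2}{L_a(p_r)}+\frac{2h(p_r)^2}{L_b(q_r)}.$$
The denominators are at most their values at $r=0$, and so is $\max(A,0)$ for each fixed $\tau$. The inequality therefore follows from (8), applied to an affine function with values $h(q_r),h(p_r)$ at $q,p$. ∎

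## 5. Proof of Theorem B

We derive a contradiction in two cases.

### Case I: $b-a\le3$

Here $b\le3$ and $a\ge-2$. Move from $p$ along the line of $E_b$ into $\{\ell>0\}$. By the formulas in Section 3, neither $\theta$ nor $l_a$ increases. By (5), $f$ does not decrease and $A$ does not increase. So $L_a$ does not increase as long as it is nonnegative. The corresponding statements hold at $q$. Thus the hypotheses of Lemma 5 hold for every quadrilateral used below.

By Lemma 4, $P_0$ has four or five sides. If it has four, apply Lemma 5 with $Q=P_0$. This gives
$$\mathcal F_{P_0}(\ell)\ge2\int_{[p^*,q^*]}\ell\,ds>0,$$
contrary to (7).

If it has five, then $b-a=3$. Up to reflection, $(a,b)$ is $(0,3)$ or $(-1,2)$. In each case we find $Q\supsetneq P_0$ with $\ell^*(z)\ge0$ and
$$\int_{P_0\cap\partial P}\ell^*\,ds\ge\int_{[p,p^*]\cup[q,q^*]}\ell^*\,ds. \tag{9}$$
Since $A>0$ near $P_0$, Lemma 5 then gives $\mathcal F_{P_0}(\ell^*)>0$, again contrary to (7).

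*The case $(0,3)$.* Take $\ell^*=L_2$, $p^*=E_2\cap E_3$ and $q^*=(0,-e_1)$. The left side of (9) minus the right side is
$$\int_0^{e_1}(e_1-r)\bigl[f(r,0)^{-3}-f(0,-r)^{-3}\bigr]dr,$$
which is nonnegative by (5).

*The case $(-1,2)$.* Take $\ell^*=\theta/f$, and let $p^*,q^*$ be the zeros of $\theta$ on the lines of $E_2,E_{-1}$. Then $\ell^*ds=\theta f^{-3}d\sigma$, and $\theta f^{-3}$ depends only on $\theta$.

Passing from $P_0$ to $Q$ replaces $E_1$ by the segment from $p^*$ to $(e_1,0)$. On both segments $\theta$ runs uniformly over $[0,d_1e_1]$. Their lattice lengths are $e_1$ and $d_1e_1/(d_1+d_2)\le e_1$, respectively. The same comparison applies to $E_0$, which proves (9).

### Case II: $b-a\ge4$

The arc $P_1\cap\partial P$ lies in $E_b\cup\dots\cup E_{a+6}$. By Lemma 4, $b-a=4$ and $P_1$ is a quadrilateral $pp'q'q$ with
$$[p,p']\subset E_b,\qquad[p',q']=E_{b+1},\qquad[q',q]\subset E_a .$$
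Let $o$ be the intersection of its diagonals. Choose affine coordinates $(u,v)$ in which
$$o=(0,0),\quad q=(-1,0),\quad p=(0,-1),\quad p'=(\alpha,0),\quad q'=(0,\beta),$$
with $\alpha,\beta>0$. Put
$$S=\alpha+\beta,\qquad\Pi=\alpha\beta,\qquad\eta=\frac{\Pi}{S+\Pi},\qquad y=1+u+v .$$
Then $y$ vanishes on $[p,q]$, $y(z)<0$, and $A=A_oy-A_qu-A_pv$. Writing $\langle\cdot\rangle$ for the $\mu$-mean over $P_1$, we have
$$\langle u\rangle=\frac{\alpha-1}3,\qquad\langle u^2\rangle=\frac{\alpha^2-\alpha+1}6,\qquad\langle uv\rangle=\frac{(\alpha-1)(\beta-1)}{12}, \tag{10}$$
and symmetrically for $v$.

**Step 1. We have $\Pi<1$ and**
$$A_p+A_q<\tfrac14A_o. \tag{11}$$

Let $m_p,m,m_q$ be the $s$-lengths of $[p,p']$, $[p',q']$, $[q',q]$. By (4), $L_{b+1}(p)\le L_a(p)$. The triangle $pp'q'$ has $\alpha$ times the area of $pqq'$, so (2) gives $m\ge\alpha m_q$. Likewise $m\ge\beta m_p$.

Let $h=y-\frac12(1+S-\eta)$. Since $\eta<\min(\alpha,\beta)$,
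$$2\int_{P_1\cap\partial P}h\,ds=m(1+\eta)-m_p(\beta-\eta)-m_q(\alpha-\eta)\ge m\Bigl(\eta-1+\frac\eta\alpha+\frac\eta\beta\Bigr)=0 .$$
As $h(z)<0$, (7) gives $\mathcal F_{P_1}(h)\le0$. Hence $\langle Ah\rangle\ge0$. By (10),
$$12\langle uh\rangle=c_\alpha,\qquad12\langle vh\rangle=c_\beta,\qquad12\langle yh\rangle=2\eta(1-\Pi),$$
where $c_t=1+S-\Pi+2\eta(t-1)$. Therefore
$$c_\alpha A_q+c_\beta A_p\le2\eta(1-\Pi)A_o. \tag{12}$$

Suppose $\Pi\ge1$. Positivity of $A$ at the four vertices places $(A_q/A_o,A_p/A_o)$ in the open rectangle $(0,1+1/\alpha)\times(0,1+1/\beta)$. Consider the affine function
$$\Psi(t,t')=(S+\Pi)\bigl[c_\alpha t+c_\beta t'+2\eta(\Pi-1)\bigr].$$
Its values at the corners of the rectangle are
$$\begin{aligned}
\Psi(0,0)&=2\Pi(\Pi-1)\ge0,\\
\Psi(1+\tfrac1\alpha,0)&=\beta^2(\alpha^2-\alpha+1+\tfrac1\alpha)+(1+\tfrac1\alpha)(S+\alpha^2)+\Pi(1+2\alpha+\tfrac1\alpha)>0,\\
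\Psi(1+\tfrac1\alpha,1+\tfrac1\beta)&=S+2S^2+S\Pi+(S^2+S^3)/\Pi>0,
\end{aligned}$$
and $\Psi(0,1+1/\beta)>0$ by symmetry. So $\Psi>0$ on the open rectangle, contradicting (12).

Thus $r=\sqrt\Pi<1$. Using $S\ge2r$ and $\eta\le r/(2+r)$, we get for every $t>0$
$$c_t-8\eta(1-\Pi)>1+2r-r^2-\frac{r(10-8r^2)}{2+r}=\frac{2-5r+7r^3}{2+r}>0 .$$
The last inequality holds because $1+1+7r^3\ge3\sqrt[3]7\,r>5r$. Now (12) implies (11).

**Step 2. We have**
$$A_oL_a(p)<24. \tag{13}$$

At $z$ we have $u+v<-1$, and also $u/\alpha-v\le1$ since $L_b(z)\ge0$. Hence $u(z)<0$.

Now take $h=\alpha/2-u$. Then $h(z)>0$, so (7) gives $\mathcal F_{P_1}(h)\ge0$. The mean of $h$ is zero on $[p,p']$ and on $[p',q']$, and it is $(1+\alpha)/2$ on $[q',q]$. By (2), $\mu(P_1)=\frac12(1+\alpha)m_qL_a(p)$. Therefore $\langle Ah\rangle\le2/L_a(p)$.

On the other hand, (10) and (11) give
$$12\langle Ah\rangle=(1+\alpha)\bigl[A_o+A_p+\beta(A_o-A_p)\bigr]+2A_q>A_o .$$
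This proves (13).

**Step 3. The piece $P_0$ has too much boundary mass.**

By (11), $A$ is nonconstant, so $k>0$. Moreover, its maximum on $P_1$ is attained at neither $p$ nor $q$. This excludes $(a,b)=(0,4)$ and $(-3,1)$, since in those cases $A$ is monotone along $P_1\cap\partial P$. Up to reflection we may therefore assume $(a,b)=(-1,3)$.

Put $\kappa=1/(k(d_1+d_2))$. By (5) and the list of edge directions, $ds\ge\kappa|dA|$ on $\partial P$, with equality on $E_a=E_{-1}$. Since $A$ and $L_a$ are affine, that equality implies
$$d\mu=\kappa\,|dA\wedge dL_a| .$$
Let $\xi_0=A_z$, $\xi_1=\min(A_p,A_q)$ and $\xi_2=\max(A_p,A_q)$. Integrating from $z$ to $p$ and from $z$ to $q$ gives
$$s_0:=s(P_0\cap\partial P)\ge\kappa(\xi_1+\xi_2-2\xi_0). \tag{14}$$

In the twisted plane, the lines of $E_a$ and $E_b$ meet at the point $O$ with
$$(u,v)=\frac{(\alpha(1+\beta),\ \beta(1+\alpha))}{1-\Pi}.$$
Both coordinates are positive, so (11) gives $A_O\ge A_o>4(A_p+A_q)$. Thus $A$ decreases along both rays of the wedge $W=\{L_a\ge0,\ L_b\ge0\}$, which has apex $O$ and contains $P$. For $0\le\xi\le A_O$, the segment $W\cap\{A=\xi\}$ has $L_a$-length
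$$L_a(p)\,\frac{A_O-\xi}{A_O-A_p}\le K:=\tfrac43L_a(p).$$

Now $P_0\subset W\cap\{\ell\ge0\}\cap\{A\ge\xi_0\}$. On this region $A\le\xi_2$, and when $\xi_1<\xi_2$ the part with $A\ge\xi_1$ is a triangle. Hence the slice $P_0\cap\{A=\xi\}$ has $L_a$-length at most $K\chi(\xi)$, where $\chi=1$ on $[\xi_0,\xi_1]$ and $\chi$ decreases linearly to $0$ on $[\xi_1,\xi_2]$.

Since $\chi$ is nonincreasing, the mean of $\xi$ with respect to $\chi\,d\xi$ is at most $(\xi_0+\xi_2)/2\le(A_p+A_q)/2$. Using (14), (11) and (13) in turn,
$$\int_{P_0}A\,d\mu\le\kappa K\cdot\frac{A_p+A_q}2\cdot\frac{\xi_1+\xi_2-2\xi_0}2\le\frac{K(A_p+A_q)}4\,s_0<\frac{A_oL_a(p)}{12}\,s_0<2s_0 .$$
So $\mathcal F_{P_0}(1)>0$, whereas (7) says $\mathcal F_{P_0}(1)=-\lambda\le0$.

Both cases are impossible, and Theorem B is proved. ∎

## 6. Choosing the conformal factor and the Reeb field

**Proposition 6.** *Every Delzant polygon admits a positive affine $f$ with $\zeta_f$ constant. It also admits one with $\zeta_f/f$ constant.*

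The second statement is due to Legendre [Le2], and we include its short proof. For the first we use the variational principle of Futaki–Ono [FO]. Their functional is not proper, and we overcome this as in Aubin's approach to the Yamabe problem.

*Proof.* Put $B=\int_{\partial P}f^{-2}d\sigma$ and $V_j=\int_Pf^{-j}dx$. Consider the scale-invariant functionals
$$\mathcal E=B^2/V_4,\qquad\mathcal S=B^3/V_3^2$$
on positive affine functions. Differentiation shows that $\zeta_f=2B/V_4$ at a critical point of $\mathcal E$, and $\zeta_f=(2B/V_3)f$ at a critical point of $\mathcal S$. We show that both functionals attain their infima.

Take a sequence with $\max_Pf=1$ and $\min_Pf\to0$. After passing to a subsequence, the minimum is attained at a fixed vertex. In lattice coordinates there, $P$ lies in the positive quadrant and agrees with it near the origin. Write $f=\epsilon+t_1x_1+t_2x_2$, with $\epsilon\to0$ and $t_1,t_2\ge0$. We may assume that $t_1,t_2$ converge and that $\lim t_2>0$.

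Suppose $\lim t_1>0$. Then
$$\epsilon B=\frac1{t_1}+\frac1{t_2}+o(1),\qquad V_4\le\frac1{6t_1t_2\epsilon^2},\qquad V_3\le\frac1{2t_1t_2\epsilon}.$$
Hence $\liminf\mathcal E\ge24$ and $\mathcal S\to\infty$.

Suppose $\lim t_1=0$, and let $e$ be the length of the edge on the $x_1$-axis. Then $\epsilon B\ge e/(\epsilon+t_1e)\to\infty$. Integrating first in $x_2$ gives $V_3\le CB$ and $V_4\le CB/\epsilon$. Hence both functionals tend to infinity.

So $\mathcal S$ attains its infimum, and $\mathcal E$ does too provided $\inf\mathcal E<24$. To check this, take $f=\epsilon+x_1+x_2$ in the coordinates above, and let $M=\max_Pf$.

An edge of length $e$ with end values $f',f''$ contributes $e/(f'f'')$ to $B$. If $f$ is nonconstant on that edge, integrality gives $e\le|f'-f''|$, so the contribution is at most $|1/f'-1/f''|$. There is at most one edge on which $f$ is constant, and there $f=M$ and $e\le M$. Summing,
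$$B\le\frac2\epsilon-\frac1M .$$
Also $V_4\ge1/(6\epsilon^2)-C$. Therefore, for small $\epsilon$,
$$\mathcal E\le24\,\frac{(1-\epsilon/(2M))^2}{1-6C\epsilon^2}<24.\qquad∎$$

## 7. Proof of Theorem A

For part 1, apply Theorem B and the Existence Theorem with $f=1$.

In parts 2 and 3, the vanishing of the relevant Futaki invariant is necessary [AM, FOW]. Conversely, suppose that $\zeta_f$ or $\zeta_f/f$ is constant. The constant is positive because $F(1)=0$, so Theorem B applies. The Existence Theorem then gives a solution of (1), which is the required cKEM metric or yields the required Sasaki metric. Finally, Proposition 6 provides a function $f$ of each kind for every Kähler class. ∎
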